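\documentclass[aip,jmp,amsmath,amssymb,preprint]{revtex4-1}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Jsp}{J_{\mathrm{sp}}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title{The ordinary and the extraordinary transition of the Ising model on the half-space $\Z^2\times\Z^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The semi-infinite Ising model with surface coupling $J$ and bulk coupling $K$ has a line of surface transitions $J=J_c(K)$, which ends at the special point $\Jsp$ as $K$ increases to the bulk critical value $K_c$. We prove that $J_c(K_c)=\Jsp$ in every dimension $d\geq 3$. For $d=3$ this was an open problem. It follows that the ordinary transition is continuous for all $J<\Jsp$, and we show that the surface two-point function is then bounded by $C/((\Jsp-J)|x|)$. For $J>\Jsp$ we prove that the surface is already ordered in a slab of finite thickness. We deduce that the critical magnetization profile is comparable to the profile near a wall of plus spins, and that their ratio is close to one outside a logarithmically thin set of depths. This establishes, for the magnetization, the predicted equivalence of the extraordinary and the normal transition. The main tool is a finite-size criterion for surface order which is uniform in the bulk coupling and does not use the infrared bound.
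\end{abstract}

\maketitle

\section{Introduction}

The semi-infinite Ising model is the basic lattice model of surface critical behaviour \cite{BH,LR,Diehl}. Its spins occupy a half-space of $\Z^d$, and neighbouring spins are coupled by $J$ in the surface layer and by $K$ elsewhere. For $K$ below the bulk critical value $K_c$, the surface orders by itself when $J$ exceeds a threshold $J_c(K)$. The curve $J_c$ reaches the bulk critical line at the special point
\begin{equation*}
\Jsp:=\lim_{K\uparrow K_c}J_c(K).
\end{equation*}
According to the classical phase diagram, this point cuts the line $K=K_c$ into two parts. For $J<\Jsp$ the surface orders together with the bulk, which is the ordinary transition. For $J>\Jsp$ the bulk orders in the presence of an ordered surface, which is the extraordinary transition.

The rigorous study of the model was begun by Fr\"ohlich and Pfister \cite{FP}. Recently Ge, Li, Mei and Xia \cite{GLMX} proved that the surface transition is sharp, that $J_c$ is locally bi-Lipschitz on $(0,K_c)$, that it is approximated there by the thresholds of thick slabs, and that $\Jsp>K_c$. These results leave out the line $K=K_c$, where the bulk transmits interactions of infinite range between the surface spins. Such interactions could conceivably order the surface on a whole interval $J_c(K_c)<J<\Jsp$, on which the surface magnetization would jump at $K_c$. For $J\leq K_c$ a jump is excluded by the continuity of the bulk transition \cite{ADS}. For $d\geq4$, the authors of \cite{GLMX} indicate how to exclude the interval with the infrared bound in the $d-1$ directions parallel to the surface. This bound is not integrable when the surface is two-dimensional, and for $d=3$ they pose the identity
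\begin{equation}\label{main}
J_c(K_c)=\Jsp
\end{equation}
as part of their first open problem. In this paper we prove (\ref{main}) for all $d\geq3$.

The idea is to separate the roles of the surface and of the bulk. We differentiate the surface two-point function $g(n)$ with respect to $J$ only. An inequality of Ginibre and Lebowitz \cite{Gin,Leb} bounds the contribution of each surface edge from below by an expression which telescopes along lattice lines. This gives
\begin{equation}\label{intro}
\partial_J\log g(2n)\geq n\,\bigl(g(n)-g(2n)\bigr),
\end{equation}
whatever the bulk coupling and the thickness of the system. Correlations can therefore be carried from distance $n$ to distance $2n$ at the price of an increase of $J$ of order $1/n$, and these increases are summable over dyadic scales. Surface order is thus decided by a finite volume, in which $K$ can be lowered. The critical bulk enters only in the comparison of free and plus boundary conditions. The same telescoping was used by Lebowitz and Pfister \cite{LP} to prove positivity of the surface tension, on which Bodineau's slab theorem \cite{Bod} rests. Here we apply it directly to the two-point function and iterate it over scales.

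A second motivation comes from the extraordinary transition. Bray and Moore \cite{BM} argued that it is equivalent to the normal transition, in which the surface is ordered by an external field. Burkhardt and Diehl \cite{BD} derived this equivalence in the limit of strong surface coupling. Our proof of (\ref{main}) shows that for every $J>\Jsp$ a slab of finite thickness is ordered. We use this slab as a source of field, and compare the magnetization profile with that of a plus wall.

Our description of the critical line omits one point. The first open problem of \cite{GLMX} also asks whether, for $d=3$, the surface magnetization vanishes on the curve $J=J_c(K)$ itself, including its endpoint $(\Jsp,K_c)$. We do not prove this.

Section \ref{S2} fixes the notation and lists the known results which we use. Section \ref{S3} contains the proof of (\ref{intro}), and Section \ref{S4} the comparison of boundary conditions. In Section \ref{S5} we state and prove the finite-size criterion, Theorem \ref{T1}, and the identity (\ref{main}), Theorem \ref{T2}. Section \ref{S6} treats the extraordinary transition in Theorem \ref{T3}. Two lemmas needed there are proved in the Appendix.

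\section{The model and the correlation inequalities}\label{S2}

\subsection{Some notations}

Let $d\geq3$. The last coordinate of a site of $\Z^d$ is its height $z$. For $H\in\{0,1,\dots,\infty\}$ we set
\begin{equation*}
\LL_H:=\{x\in\Z^d:\ 0\leq z\leq H\},\qquad \Sigma:=\LL_0 .
\end{equation*}
An edge with both endpoints in $\Sigma$ has coupling $J_{uv}=J\geq0$, and every other edge has coupling $J_{uv}=K\geq0$. The weight of a configuration $\sigma\in\{\pm1\}^\Lambda$ in a finite set $\Lambda\subset\LL_H$ is $\exp(\sum J_{uv}\sigma_u\sigma_v)$. The expectation $\av{\cdot}^0_\Lambda$ has free boundary conditions, and in $\av{\cdot}^+_\Lambda$ the spins of $\LL_H\setminus\Lambda$ are equal to $+1$. Their limits as $\Lambda\uparrow\LL_H$ are written $\av{\cdot}^0$ and $\av{\cdot}^+$. We put $\sigma_A:=\prod_{x\in A}\sigma_x$ and $\av{X;Y}:=\av{XY}-\av X\av Y$.

With $e_1,\dots,e_d$ the unit vectors, the magnetization profile and the surface two-point function are
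\begin{equation*}
m(z):=\av{\sigma_{ze_d}}^+,\qquad g(n):=\av{\sigma_0\sigma_{ne_1}}^0 .
\end{equation*}
They depend on $(J,K,H)$, and we display these parameters only when needed. We define two thresholds,
\begin{equation*}
J_c(K,H):=\inf\{J:\ m(0)>0\},\qquad J^0(K,H):=\inf\{J:\ \inf_n g(n)>0\},
\end{equation*}
and we omit $H$ when $H=\infty$. Both are nonincreasing in $K$ and $H$. Since $\Sigma$ contains a copy of $\Z^2$, both are smaller than $1$. Fixing to $+1$ the spins outside two distant boxes centred at $0$ and $ne_1$ gives $\inf_n g(n)\leq m(0)^2$, so that
\begin{equation}\label{easy}
J_c(K,H)\leq J^0(K,H).
\end{equation}

\subsection{The correlation inequalities}

We use the Griffiths and FKG inequalities, the Edwards--Sokal coupling and the comparison of random-cluster measures in their standard forms \cite{FV,Gri}. We also need the following facts about a ferromagnet on a finite graph. Fix a site $x$, and let $f(\bh)$ be the expectation of $\sigma_x$ in the external field $\bh=(h_u)$. Then $f$ is odd and $\partial_uf=\av{\sigma_x;\sigma_u}\geq0$.

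\begin{itemize}
\item (GHS inequality \cite{GHS}) For $\bh\geq0$ all second derivatives of $f$ are nonpositive. Hence, for $0\leq\bh\leq\bh'$, $\bk\geq0$ and $0\leq\lambda\leq1$,
\begin{gather}
f(\bh'+\bk)-f(\bh')\leq f(\bh+\bk)-f(\bh)\leq\sum_uk_u\,\partial_uf(\bh),\label{ghs1}\\
\sum_uh_u\,\partial_uf(\bh)\leq f(\bh),\qquad f(\lambda\bh)\geq\lambda f(\bh).\label{ghs2}
\end{gather}

\item (Ding--Song--Sun inequality \cite{DSS}) For every real field $\bh$ and every $\bk\geq0$,
\begin{equation}\label{dss}
f(\bh+\bk)-f(\bh-\bk)\leq2f(\bk).
\end{equation}

\item (Ginibre--Lebowitz inequality \cite{Gin,Leb}) Let $\av\cdot$ and $\av\cdot'$ have weights $\exp(\sum_XJ_X\sigma_X)$ and $\exp(\sum_XJ'_X\sigma_X)$, where $J_X\geq|J'_X|$. For all sets $A,B,C$,
\begin{equation}\label{leb}
\av{\sigma_A\sigma_B}-\av{\sigma_A}\av{\sigma_B}'\geq
\bigl|\av{\sigma_A\sigma_B\sigma_C}\av{\sigma_C}'-\av{\sigma_A\sigma_C}\av{\sigma_B\sigma_C}'\bigr| .
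\end{equation}
We recall the reason. In the product measure put $t_x=\sigma_x\sigma'_x$. Given $t$, the spins $\sigma$ form a ferromagnet with couplings $J_X+J'_Xt_X\geq0$. Therefore $(1\pm t_C)(1-t_B)\sigma_A\sigma_B$ has nonnegative expectation, which is (\ref{leb}).
\end{itemize}

\subsection{The bulk theory}

Two properties of the homogeneous model on $\Z^d$ at $K=K_c$ will be used.
\begin{itemize}
\item (Continuity \cite{ADS}) Let $\mu(\ell)$ be the magnetization at the centre of the cube $[-\ell,\ell]^d$ with plus boundary conditions. Then
\begin{equation}\label{ads}
\lim_{\ell\to\infty}\mu(\ell)=0 .
\end{equation}
\item (Simon's lower bound \cite{Sim,MMS}) There is $c>0$ such that for all $n\geq1$
\begin{equation}\label{simon}
\av{\sigma_0\sigma_{ne_d}}_{\Z^d,K_c}\geq c\,n^{1-d}.
\end{equation}
\end{itemize}

\section{The surface two-point function}\label{S3}

In this section $J>0$, while $K\geq0$ and $H$ are arbitrary.

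\subsection{Reflection properties}

We write $(t,y)$ for the surface site $te_1+ye_2$, and $G(t,y):=\av{\sigma_0\sigma_{(t,y)}}^0$. This function is positive, even in each variable and symmetric in $t$ and $y$. The model is invariant under reflections in the coordinate and diagonal hyperplanes perpendicular to $\Sigma$. This has two standard consequences.

\begin{itemize}
\item (Messager--Miracle-Sol\'e inequalities \cite{MMS}) The function $G(t,y)$ is nonincreasing in $|t|$ and in $|y|$. Moreover
\begin{equation}\label{mms}
G(t,y)\geq g(t+|y|)\quad\text{for }t\geq|y|,\qquad
\av{\sigma_0\sigma_x}^0\leq g(|x|_\infty)\quad\text{for }x\in\Sigma .
\end{equation}
\item (Log-convexity) Reflection positivity through sites and between sites \cite{FILS} gives $g(n)^2\leq g(n-1)g(n+1)$ for $n\geq1$. In other words,
\begin{equation}\label{convex}
n\mapsto g(n+1)/g(n)\quad\text{is nondecreasing.}
\end{equation}
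\end{itemize}

\subsection{The differential inequality}

\begin{proposition}\label{P1}
Let $n\geq1$. The nondecreasing function $J\mapsto g(2n)$ satisfies, for almost every $J>0$,
\begin{equation}\label{diff}
\partial_J\log g(2n)\geq n\,\bigl(g(n)-g(2n)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $o=(0,0)$ and $o'=(2n,0)$. In a finite volume with free boundary conditions,
\begin{equation*}
\partial_J\av{\sigma_o\sigma_{o'}}=\sum_{\{u,v\}}\av{\sigma_o\sigma_{o'};\sigma_u\sigma_v},
\end{equation*}
where the sum runs over the surface edges and every term is nonnegative. We apply (\ref{leb}) to two identical systems, with $\sigma_A=\sigma_o\sigma_{o'}$, $\sigma_B=\sigma_u\sigma_v$ and $\sigma_C=\sigma_o\sigma_u$. This gives
\begin{equation*}
\av{\sigma_o\sigma_{o'};\sigma_u\sigma_v}\geq\av{\sigma_o\sigma_u}\av{\sigma_{o'}\sigma_v}-\av{\sigma_o\sigma_v}\av{\sigma_{o'}\sigma_u}.
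\end{equation*}
We keep only the edges $u=(t,y)$, $v=(t+1,y)$ with $0\leq t<2n$ and $|y|\leq n/2$. We integrate over an interval of $J$, pass to infinite volume by dominated convergence, and differentiate again. For almost every $J$ we obtain
\begin{equation}\label{sum}
\partial_Jg(2n)\geq\sum_{|y|\leq n/2}\ \sum_{t=0}^{2n-1}\bigl[G(t,y)\,G(2n-t-1,y)-G(t+1,y)\,G(2n-t,y)\bigr].
\end{equation}

Since $G(2n-t-1,y)\geq G(2n-t,y)\geq G(2n,y)$ and $G(t,y)\geq G(t+1,y)$, the bracket is at least $G(2n,y)\,[G(t,y)-G(t+1,y)]$. The sum over $t$ telescopes, and it is therefore at least
\begin{equation*}
T(y):=G(2n,y)\,\bigl[G(0,y)-G(2n,y)\bigr].
\end{equation*}
Let $0\leq y\leq n/2$. We have $G(0,y)=g(y)\geq g(n)$, and $g(2n+y)\leq G(2n,y)\leq g(2n)$ by (\ref{mms}). Hence
\begin{equation*}
T(y)\geq g(2n+y)\,g(y)\Bigl(1-\frac{g(2n)}{g(n)}\Bigr).
\end{equation*}
By (\ref{convex}), $g(2n+y)/g(2n)\geq g(2y)/g(y)\geq g(n)/g(y)$. Thus $T(y)\geq g(2n)\,(g(n)-g(2n))$. The function $T$ is even, and (\ref{sum}) contains $2\lfloor n/2\rfloor+1\geq n$ values of $y$. This proves (\ref{diff}).
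\end{proof}

\section{The boundary conditions at infinity}\label{S4}

Proposition \ref{P1} concerns the free state, whereas $J_c$ is defined by the plus state. To compare them we first record that a critical bulk screens distant fields.

\begin{lemma}\label{L1}
(Screening) Consider a ferromagnet on a finite subgraph of $\Z^d$, and a site $x$. Suppose that all edges meeting the cube $x+[-\ell,\ell]^d$ have coupling at most $K_c$. If $\bh,\bk\geq0$ and $\bk$ vanishes on this cube, then $f(\bh+\bk)-f(\bh)\leq\mu(\ell)$.
\end{lemma}

\begin{proof}
By (\ref{ghs1}) the difference is at most $f(\bk)$. Fixing to $+1$ all spins outside the cube, we get $f(\bk)\leq\mu(\ell)$ from the Griffiths inequalities.
\end{proof}

The next proof adapts an argument of Lebowitz \cite{Leb} to the half-space.

\begin{proposition}\label{P2}
For $0\leq K\leq K_c$ we have $J_c(K)=J^0(K)$.
\end{proposition}

\begin{proof}
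Let $e^+(J)\geq e^0(J)$ be the expectations of $\sigma_0\sigma_{e_1}$ in the plus and in the free state. We first show that they agree for almost every $J$.

Fix $J_1>0$ and let $\Lambda=[-N,N]^{d-1}\times[0,R]$ with $R\geq2$. Let $b_u$ be $\max(J_1,K)$ times the number of neighbours of $u$ in $\LL_\infty\setminus\Lambda$. We denote by $Z(J,\bh)$ and $\av\cdot_{J,\bh}$ the partition function and the expectation in $\Lambda$ with free boundary conditions and field $\bh$, and we set
\begin{equation*}
D(J):=\log\frac{Z(J,\bb)}{Z(J,0)}=\int_0^1ds\sum_ub_u\av{\sigma_u}_{J,s\bb}.
\end{equation*}
For $J\leq J_1$ and a surface edge $\{u,v\}\subset\Lambda$, the Griffiths inequalities give $\av{\sigma_u\sigma_v}_{J,\bb}\geq e^+(J)$ and $\av{\sigma_u\sigma_v}_{J,0}\leq e^0(J)$. Therefore
\begin{equation}\label{Dlow}
D(J_1)-D(0)\geq N^{d-1}\int_0^{J_1}\bigl(e^+(J)-e^0(J)\bigr)\,dJ .
\end{equation}

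For an upper bound we estimate $\av{\sigma_u}_{J_1,s\bb}-\av{\sigma_u}_{0,s\bb}$. Let $u$ have height $R$. The first term increases if the spins of $\Sigma$ are fixed to $+1$, and the second decreases if they are deleted. The two resulting systems differ only by a field $K$ at height $1$. By Lemma \ref{L1} the difference is at most $\mu(R-2)$. There are $O(N^{d-2}R)$ other sites with $b_u\neq0$, and for these we bound the difference by $1$. Together with (\ref{Dlow}) this yields
\begin{equation*}
\int_0^{J_1}\bigl(e^+(J)-e^0(J)\bigr)\,dJ\leq C\Bigl(\mu(R-2)+\frac RN\Bigr),
\end{equation*}
where $C$ does not depend on $N$ and $R$. We let $N\to\infty$, then $R\to\infty$, and use (\ref{ads}). The integral vanishes.

Now let $J>0$ be such that $e^+(J)=e^0(J)$, and let $\{u,v\}$ be a surface edge. We apply (\ref{leb}) to the plus and the free measure, with $A=\emptyset$, $\sigma_B=\sigma_u\sigma_v$ and $\sigma_C=\sigma_0\sigma_u$. In the infinite volume limit the left-hand side is zero, so that
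\begin{equation*}
\av{\sigma_0\sigma_v}^+\av{\sigma_0\sigma_u}^0=\av{\sigma_0\sigma_u}^+\av{\sigma_0\sigma_v}^0 .
\end{equation*}
The ratio $\av{\sigma_0\sigma_u}^0/\av{\sigma_0\sigma_u}^+$ is thus constant on $\Sigma$, and it equals $1$ at $u=0$. Hence $g(n)=\av{\sigma_0\sigma_{ne_1}}^+\geq m(0)^2$ for all $n$. It follows that almost every $J>J_c(K)$ satisfies $J\geq J^0(K)$. The converse inequality is (\ref{easy}).
\end{proof}

\section{Results and Proofs}\label{S5}

We can now state the finite-size criterion. It is valid for all values of the parameters.

\begin{theorem}\label{T1}
(Finite-size criterion) Let $d\geq3$, $J>0$, $K\geq0$ and $0\leq H\leq\infty$. For every $n\geq1$,
\begin{equation}\label{crit}
J^0(K,H)\leq J+\frac{88}{n\,g_{J,K,H}(n)} .
\end{equation}
\end{theorem}

Applied at the bulk critical point, it gives the main result.

\begin{theorem}\label{T2}
(Locality at bulk criticality) Let $d\geq3$. For every $J>J_c(K_c)$ there exist $K<K_c$ and $H<\infty$ such that $J>J_c(K,H)$. In particular
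\begin{equation}\label{local}
J_c(K_c)=\Jsp=\lim_{H\to\infty}J_c(K_c,H).
\end{equation}
\end{theorem}

\begin{corollary}\label{C1}
(The ordinary transition) Let $d\geq3$ and $0<J<\Jsp$. At $(J,K_c)$ the half-space model has a unique Gibbs state, and
\begin{equation}\label{decay}
\av{\sigma_0\sigma_x}\leq\frac{88}{(\Jsp-J)\,|x|_\infty},\qquad x\in\Sigma\setminus\{0\}.
\end{equation}
For every $z$, the magnetization $m(z)$ tends to $0$ as $(J',K')\to(J,K_c)$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item For $d=3$, the decay in (\ref{decay}) is the one which the infrared bound gives in the bulk. When $J>K_c$ the half-space correlations are not dominated by the bulk ones through the Griffiths inequalities, so (\ref{decay}) is not a consequence of that bound.
\item The same proof gives (\ref{decay}) for all $K\leq K_c$ and $0<J<J_c(K)$, with $J_c(K)$ in place of $\Jsp$.
\item The bound (\ref{decay}) degenerates at $J=\Jsp$. This is why the special point itself is not covered.
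\end{itemize}
\end{remark}

\subsection{Proof of Theorem \ref{T1}}

\textit{Outline of the proof:} We go through the scales $2^jn_0$. At each of them we increase $J$ until $g$ loses at most a fraction $\varepsilon_j$ of its value between two consecutive scales. Proposition \ref{P1} bounds the necessary increase of $J$, and log-convexity supplies the initial bound at the next scale.

\begin{proof}
Let $n_0$ maximize $k\,g_J(k)$ over $1\leq k\leq n$. It suffices to prove (\ref{crit}) with $n_0$ in place of $n$. If $n_0=1$ there is nothing to prove, because $g_J(1)\leq1$ and $J^0<1$. We assume $n_0\geq2$ and set
\begin{gather*}
\gamma:=g_J(n_0),\qquad a_j(J'):=g_{J'}(2^jn_0),\qquad\varepsilon_j:=\frac1{(j+1)^2},\\
\pi_j:=\prod_{i=1}^j(1-\varepsilon_i)=\frac{j+2}{2(j+1)}\geq\frac12,\qquad
\delta_j:=\frac4{2^{j-1}n_0\,\varepsilon_j\,\gamma}.
\end{gather*}
We construct $J_0=J$ and $J_j\in[J_{j-1},J_{j-1}+\delta_j]$ such that
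\begin{equation}\label{ind}
a_j(J_j)\geq\pi_j\gamma,\qquad a_{j+1}(J_j)\geq\gamma/4 .
\end{equation}

\begin{itemize}
\item \underline{The case $j=0$:} The first bound is an equality. The choice of $n_0$ gives $g_J(n_0)/g_J(n_0-1)\geq1-1/n_0$. By (\ref{convex}), $g_J(2n_0)\geq(1-1/n_0)^{n_0}\gamma\geq\gamma/4$.

\item \underline{From $j-1$ to $j$:} Suppose that $a_j<(1-\varepsilon_j)a_{j-1}$ on the whole interval $I=[J_{j-1},J_{j-1}+\delta_j]$. Then $a_{j-1}-a_j\geq\varepsilon_ja_j$ on $I$, and Proposition \ref{P1} gives
\begin{equation*}
\partial_J\bigl(-1/a_j\bigr)\geq2^{j-1}n_0\,\varepsilon_j\qquad\text{almost everywhere on }I.
\end{equation*}
The increment of a nondecreasing function is at least the integral of its derivative. Hence $1/a_j(J_{j-1})>2^{j-1}n_0\varepsilon_j\delta_j=4/\gamma$, which contradicts the induction hypothesis.

There is therefore $J_j\in I$ with $a_j(J_j)\geq(1-\varepsilon_j)\,a_{j-1}(J_j)$. As $a_{j-1}$ is nondecreasing, the first bound in (\ref{ind}) follows. By (\ref{convex}) we have $a_{j+1}/a_j\geq(a_j/a_{j-1})^2$. Consequently
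\begin{equation*}
a_{j+1}(J_j)\geq(1-\varepsilon_j)^2a_j(J_j)\geq\frac9{16}\cdot\frac\gamma2\geq\frac\gamma4 .
\end{equation*}
\end{itemize}

Since $\sum_{j\geq1}(j+1)^22^{1-j}=22$, every $J_j$ is at most $J':=J+88/(n_0\gamma)$. By (\ref{ind}), $g_{J'}(2^jn_0)\geq\gamma/2$ for all $j$. The function $g_{J'}$ is nonincreasing, so its infimum is positive and $J^0(K,H)\leq J'$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}
Choose $J'$ with $J_c(K_c)<J'<J$. By Proposition \ref{P2},
\begin{equation*}
\gamma:=\inf_n\,g_{J',K_c,\infty}(n)>0 .
\end{equation*}
Fix $n$ so large that $176/(n\gamma)<J-J'$. There is a finite set $\Lambda$ such that $\av{\sigma_0\sigma_{ne_1}}^0_\Lambda>\gamma/2$ at the couplings $(J',K_c)$. This expectation is continuous in $K$, so the inequality persists for some $K<K_c$. Choose $H<\infty$ with $\Lambda\subset\LL_H$. Then $g_{J',K,H}(n)>\gamma/2$. From (\ref{easy}) and Theorem \ref{T1} we obtain
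\begin{equation*}
J_c(K,H)\leq J^0(K,H)\leq J'+\frac{176}{n\gamma}<J .
\end{equation*}
By monotonicity, $\Jsp$ and $\lim_{H'\to\infty}J_c(K_c,H')$ both lie between $J_c(K_c)$ and $J_c(K,H)$. Letting $J\downarrow J_c(K_c)$ proves (\ref{local}).
\end{proof}

\subsection{Proof of Corollary \ref{C1}}

\begin{proof}
By Theorem \ref{T2} we have $J<J_c(K_c)$, so $m(0)=0$. Since $\av{\sigma_0}^+\geq\av{\sigma_0\sigma_x}^+\av{\sigma_x}^+$ and $\av{\sigma_0\sigma_x}^+>0$, the plus state has zero magnetization at every site. By the FKG inequality the Gibbs state is unique. Proposition \ref{P2} and Theorem \ref{T2} give $J^0(K_c)=\Jsp$, so (\ref{decay}) follows from (\ref{crit}) and (\ref{mms}). Finally, $m(z)$ is a decreasing limit of continuous functions of the couplings. It is thus upper semicontinuous, and being nonnegative it is continuous wherever it vanishes.
\end{proof}

\section{The extraordinary vs the normal transition}\label{S6}

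Throughout this section and the Appendix, $K=K_c$. For $z\geq1$, let $m_+(z)$ be the magnetization at height $z$ in the half-space when all spins of $\Sigma$ are fixed to $+1$. By Lemma \ref{L1} and (\ref{ads}), free and plus boundary conditions at infinity give the same value. The function $m_+$ is nonincreasing, and it satisfies
\begin{equation}\label{mplus}
c\,z^{-(d-1)/2}\leq m_+(z)\leq\mu(z-1).
\end{equation}
The upper bound follows from the Griffiths inequalities. For the lower bound, fix to $+1$ the spins of the hyperplane halfway between $0$ and $2ze_d$, and use (\ref{simon}).

\begin{theorem}\label{T3}
(Equivalence of the profiles) Let $d\geq3$ and $J>\Jsp$, and let $m$ be the profile of the half-space model at $(J,K_c)$.
\begin{itemize}
\item[(a)] There is $c_J>0$ such that $c_J\,m_+(z)\leq m(z)\leq m_+(z)$ for all $z\geq1$.
\item[(b)] For every $\varepsilon>0$ there is $k$ such that $m(z)\geq(1-\varepsilon)\,m_+(z+k)$ for all large $z$.
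\item[(c)] For every $\varepsilon>0$, the inequality $m(z)\geq(1-\varepsilon)\,m_+(z)$ fails for at most $O(\log Z)$ values $z\leq Z$, as $Z\to\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
The bound $m\leq m_+$ follows from the Griffiths inequalities. By Theorem \ref{T2} we can fix $H<\infty$ such that the slab $\LL_H$ has positive surface magnetization at $(J,K_c)$. Its magnetization at height $H$ is then positive too.

Let $x=ze_d$ with $z>H$, let $N\geq z$, and set
\begin{equation*}
B:=[-N,N]^{d-1},\qquad U:=B\times[H+1,N].
\end{equation*}
For a real function $\bh$ on $B$, we write $f(\bh)$ for the magnetization at $x$ in the box $U$, with free boundary conditions and field $\bh$ on its bottom layer. We also identify $B$ with the layer $B\times\{H\}$. We compare both $m$ and $m_+$ with $f(h\one_B)$ for a small constant $h$. Fix $0<\varepsilon<1$.

\begin{itemize}
\item \underline{The ordered slab dominates a weak field:} Let $\phi_H$ be the infinite volume wired random-cluster measure of the slab. It is ergodic under horizontal translations, and a site at height $H$ is connected to infinity with positive probability. Hence there is an odd $L$ such that a $(d-1)$-dimensional cube of side $L$ at height $H$ is connected to infinity with $\phi_H$-probability at least $1-\varepsilon$. We take $N$ such that $L$ divides $2N+1$, and tile $B$ by such cubes.

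Let $\Lambda=B\times[0,N]$, and let $\phi$ be the wired random-cluster measure which represents $\av\cdot^+_\Lambda$. Let $\omega$ be its configuration on the edges with both endpoints in $\LL_H$. We denote by $\eta\subset B$ the set of sites at height $H$ which $\omega$ connects to the wired boundary. The law of $\omega$ dominates the restriction of $\phi_H$, so $\eta$ meets each cube with probability at least $1-\varepsilon$.

Given $\omega$, the remaining edges form a random-cluster model in which $\eta$ is wired to the boundary. The probability that $x$ is connected to the boundary decreases if we keep only the edges of $U$ and the edges joining $U$ to $\eta$. It then equals $f(K\one_\eta)$. By Lemma \ref{LA} there is $h\in(0,K]$, depending only on $d$ and $L$, such that
\begin{equation}\label{step1}
\av{\sigma_x}^+_\Lambda\geq\E f(K\one_\eta)\geq(1-\varepsilon)\,f(h\one_B).
\end{equation}
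By (\ref{ghs2}), $f(h\one_B)\geq(h/K)\,f(K\one_B)$, and $f(K\one_B)\to m_+(z-H)\geq m_+(z)$ as $N\to\infty$. This proves (a) for $z>H$. For the finitely many remaining heights it suffices that $m(z)>0$.

\item \underline{A weak field dominates a distant plus wall:} Let $k\geq1$. Consider the box $\Lambda'=B\times[H-k+1,N]\subset\Z^d$ with all couplings equal to $K$, with plus spins at height $H-k$, and with free boundary conditions on its other faces. Conditioning on the spins $\sigma$ at height $H$ gives $\av{\sigma_x}_{\Lambda'}=\E f(K\sigma)$.

In the Edwards--Sokal coupling, let $\eta'$ be the set of sites at height $H$ which are connected to the plus wall, and write $\sigma=\one_{\eta'}+\xi$. Given the clusters, $\xi$ and $-\xi$ have the same law. Since $f$ is odd, (\ref{dss}) implies
\begin{equation*}
\E f(K\sigma)=\tfrac12\,\E\bigl[f(K\xi+K\one_{\eta'})-f(K\xi-K\one_{\eta'})\bigr]\leq\E f(K\one_{\eta'}).
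\end{equation*}
Each site belongs to $\eta'$ with probability at most $m_+(k)$. By (\ref{mplus}) and (\ref{ads}) we can choose $k$, independently of $z$ and $N$, such that $Km_+(k)\leq\varepsilon h$. Lemma \ref{LB} then gives
\begin{equation}\label{step2}
\av{\sigma_x}_{\Lambda'}\leq(1+\varepsilon)\,f(h\one_B).
\end{equation}
We combine (\ref{step1}) and (\ref{step2}) and let $N\to\infty$. For all $z>H$,
\begin{equation*}
m(z)\geq\frac{1-\varepsilon}{1+\varepsilon}\,m_+(z-H+k)\geq(1-2\varepsilon)\,m_+(z+k).
\end{equation*}
As $\varepsilon$ is arbitrary, this proves (b).

\item \underline{Removal of the shift:} By telescoping and (\ref{mplus}),
\begin{equation*}
\sum_{z=1}^Z\log\frac{m_+(z)}{m_+(z+k)}\leq k\log\frac1{m_+(Z+k)}=O(\log Z).
\end{equation*}
All terms are nonnegative. Hence $m_+(z+k)\geq(1-\varepsilon)\,m_+(z)$ for all but $O(\log Z)$ values $z\leq Z$, and (c) follows from (b).
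\end{itemize}
\end{proof}

\begin{remark}
\begin{itemize}
\item By (a), the exponent of the critical profile, if it exists, is the same for all $J>\Jsp$ as for the plus wall. By (c), the same holds for the amplitude, whenever both amplitudes exist.
\item The hypothesis $J>\Jsp$ is used only to make $\eta$ meet most cubes. With a positive field on $\Sigma$ this holds for $H=0$ and every $J\geq0$, because $\eta$ then dominates a Bernoulli set of positive density. Theorem \ref{T3} therefore also holds for every positive surface field.
\end{itemize}
\end{remark}

\appendix

\section{Some properties of the magnetization in a random boundary field}

We keep the notations $B$, $U$ and $f$ of Section \ref{S6}. In particular $f(0)=0$.

\begin{lemma}\label{LA}
For every $L\geq1$ there is $h\in(0,K]$, depending only on $d$ and $L$, with the following property. Let $B$ be tiled by cubes of side $L$, and let $\eta$ be a random subset of $B$ which meets each cube with probability at least $1-\varepsilon$. Then
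\begin{equation*}
\E f(K\one_\eta)\geq(1-\varepsilon)\,f(h\one_B).
\end{equation*}
\end{lemma}

\begin{proof}
\begin{itemize}
\item We first compare the derivatives of $f$ at nearby sites. Suppose that all fields lie in $[0,K]$, and let $u,v$ be neighbours in the bottom layer of $U$. By the GHS inequality, $\av{\sigma_u;\sigma_v}$ decreases when all other spins are fixed to $+1$. It is therefore at least a constant $c_0\in(0,1]$ which depends only on $d$. The FKG inequality for the measure conditioned on $\sigma_u$ gives
\begin{equation*}
\av{\sigma_x;\sigma_v}\geq\frac{\av{\sigma_x;\sigma_u}\av{\sigma_u;\sigma_v}}{\av{\sigma_u;\sigma_u}}\geq c_0\av{\sigma_x;\sigma_u}.
\end{equation*}
Thus $\partial_vf\geq c_0^{dL}\,\partial_uf$ whenever $u$ and $v$ lie in the same cube. We set $h:=Kc_0^{dL}L^{1-d}$.

\item Let $\bar\eta$ be the union of the cubes which meet $\eta$. Choose one point $v_Q\in\eta$ in each such cube $Q$, and let $\eta_0$ be the set of these points. Along the fields $(1-t)K\one_{\eta_0}+t\,h\one_{\bar\eta}$, $0\leq t\leq1$, we have
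\begin{equation*}
\frac{df}{dt}=\sum_{Q\subset\bar\eta}\Bigl(h\sum_{u\in Q}\partial_uf-K\,\partial_{v_Q}f\Bigr)\leq0 .
\end{equation*}
Hence $f(K\one_\eta)\geq f(K\one_{\eta_0})\geq f(h\one_{\bar\eta})$.

\item It remains to apply the usual greedy bound for a submodular function. Enumerate all cubes as $Q_1,\dots,Q_r$, and put
\begin{equation*}
w_i:=f(h\one_{Q_1\cup\dots\cup Q_i})-f(h\one_{Q_1\cup\dots\cup Q_{i-1}})\geq0 .
\end{equation*}
We add the cubes of $\bar\eta$ one at a time in this order. By (\ref{ghs1}), the addition of $Q_i$ increases $f$ by at least $w_i$. So $f(h\one_{\bar\eta})\geq\sum_{i:\,Q_i\subset\bar\eta}w_i$. Taking the expectation and using $\sum_iw_i=f(h\one_B)$ completes the proof.
\end{itemize}
\end{proof}

\begin{lemma}\label{LB}
Let $h>0$, and let $\eta'$ be a random subset of $B$ which contains each site with probability at most $\rho$. Then
\begin{equation*}
\E f(K\one_{\eta'})\leq\Bigl(1+\frac{K\rho}h\Bigr)f(h\one_B).
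\end{equation*}
\end{lemma}

\begin{proof}
By monotonicity and (\ref{ghs1}),
\begin{equation*}
f(K\one_{\eta'})\leq f(h\one_B+K\one_{\eta'})\leq f(h\one_B)+K\sum_{u\in\eta'}\partial_uf(h\one_B).
\end{equation*}
The expectation of the last sum is at most $\rho\sum_{u\in B}\partial_uf(h\one_B)$, which is at most $(\rho/h)f(h\one_B)$ by (\ref{ghs2}).
\end{proof}

\end{document}
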